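\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathbb U}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Interpolating families]{Interpolating families of continuous functions determine the dimension and the Lindel\"of number}
\author{Claude}
\date{Autonomous unpublished manuscript}

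\begin{abstract}
Let $X$ and $Y$ be completely regular spaces, and let $C_p(X)$ denote the space of continuous real functions on $X$ with the topology of pointwise convergence. We prove that if $C_p(X)$ and $C_p(Y)$ are homeomorphic, then $X$ and $Y$ have the same covering dimension and the same Lindel\"of number, and one of them has the Menger property if and only if the other does. In particular, the function spaces on the Cantor set, the interval and the square are pairwise non-homeomorphic. We also prove that there is an infinite metrizable compact space $X$ such that $C_p(X)$ is not homeomorphic to $C_p(X)\times C_p(X)$. These results answer questions of Arhangel'ski\u{\i}. The invariance theorems hold for metric-valued functions, and the whole function space can be replaced by any family that interpolates approximately on the finite subsets of $\beta X$. As an application, the precompact topology induced on an abelian group by a compact independent set of characters determines the dimension of that set.
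\end{abstract}

\thanks{{\em 2020 Mathematics Subject Classification.} Primary 54C35; 54F45; 54D20. Secondary 22A05; 43A46; 54F15.\\
{\em Key Words and Phrases:} Pointwise convergence; Interpolating family; $t$-equivalence; Covering dimension; Lindel\"of number; Menger property; Cook continuum; Precompact group}


\maketitle

\section{Introduction}

Let $X$ be a topological space and let $M$ be a metric space. We write $C_p(X,M)$ for the set $C(X,M)$ of continuous functions with the topology inherited from $M^X$, and $C_p(X)$ for $C_p(X,\R)$. Ferrer, Hern\'andez and T\'arrega \cite{FHT} study a set $G\subseteq C(X,M)$ through the size of its closure in $M^X$. For continuous homomorphisms of a \v{C}ech-complete group into a compact group, they show that the failure of equicontinuity produces a copy of $\beta\omega$ in that closure and, when the range is a unitary group, an infinite interpolation set. Behind results of this kind lies a general question: how much of the action of $G$ on $X$ is recorded by the pointwise topology?

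Here we consider this question when the closure of $G$ is as large as possible, so that arbitrary values can be approximately interpolated on finite sets. The closure $M^X$ then remembers at most the cardinality of $X$, and we ask what the topological space $G$ itself remembers. For $G=C_p(X)$ this is the problem of finding the invariants of \emph{$t$-equivalence}: two spaces $X$ and $Y$ are $t$-equivalent when $C_p(X)$ and $C_p(Y)$ are homeomorphic. The following results are classical. They assume that the homeomorphism respects some additional structure. As usual, $l(X)$ is the least infinite cardinal $\kappa$ such that every open cover of $X$ has a subcover of size at most $\kappa$.

\begin{thm}[Pestov \cite{Pestov}, Gul'ko \cite{Gulko93}, Velichko \cite{Velichko}, Bouziad \cite{Bouziad}]\label{linear}
Let $X$ and $Y$ be completely regular spaces.
\begin{enumerate}[(a)]
\item If $C_p(X)$ and $C_p(Y)$ are linearly homeomorphic, or just uniformly homeomorphic, then $\dim X=\dim Y$.
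\item If $C_p(X)$ and $C_p(Y)$ are linearly homeomorphic, then $l(X)=l(Y)$.
\end{enumerate}
\end{thm}

Arhangel'ski\u{\i} asked whether the dimension and the Lindel\"of property are preserved by arbitrary homeomorphisms. The standard test cases are whether $[0,1]$ is $t$-equivalent to the Cantor set or to $[0,1]^2$ (see \cite{Arh90,Arh92,Mar02}). Arbitrary homeomorphisms are much more flexible than linear ones. For instance, $[0,1]$ is $t$-equivalent to $\R$ \cite{GK}, and all countable non-discrete metrizable spaces are $t$-equivalent \cite{DMM}. In the positive direction, Okunev \cite{Okunev} transferred properties of all the finite powers of $Y$ to $X$, and Cauty \cite{Cauty} proved that $[0,1]$ is not $t$-equivalent to the Hilbert cube. The result closest to ours is the following one.

\begin{thm}[Marciszewski \cite{Mar00}]\label{marc}
If $X$ and $Y$ are $t$-equivalent separable metrizable spaces, then $X$ is a countable union of $G_\delta$-subsets, each of them homeomorphic to a $G_\delta$-subset of $Y$.
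\end{thm}

This theorem cannot distinguish finite dimensions, because a cube $[0,1]^n$ is a finite union of zero-dimensional $G_\delta$-sets. We shall replace the $G_\delta$-sets by closed sets and answer both questions of Arhangel'ski\u{\i}. We are not aware of an earlier solution to either.

Throughout the paper, spaces are nonempty, completely regular and Hausdorff. The letters $M$ and $N$ stand for separable metric spaces with at least two points, and $\overline M$ and $\overline N$ are fixed metrizable compactifications of them. Each $g\in C(X,M)$ has a continuous extension $g^\beta\colon\beta X\to\overline M$. The covering dimension $\dim$ is defined by means of finite cozero covers.

\begin{defn}\label{interpolating}
A set $G\subseteq C(X,M)$ is an \emph{interpolating family} if, given distinct points $x_1,\dots,x_k\in\beta X$ and nonempty open sets $J_1,\dots,J_k\subseteq\overline M$, there is $g\in G$ such that $g^\beta(x_i)\in J_i$ for all $i$. We give $G$ the topology of pointwise convergence on $X$.
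\end{defn}

\begin{rem}\label{examples}
When $X$ is compact, the definition just says that $G$ is dense in $M^X$. Thus the polynomials with rational coefficients form a countable interpolating family on $[0,1]^n$. If $M$ is path-connected, then $C(X,M)$ is an interpolating family for every $X$: compose a path in $M$ that visits $J_1,\dots,J_k$ with a suitable continuous function $\beta X\to[0,1]$. So the next three theorems apply to $C_p(X)$, to its subspace of bounded functions, and to $C_p(X,M)$ when $M$ is a connected Lie group.
\end{rem}

Our first two results concern homeomorphisms.

\begin{thmx}\label{thmA}
Let $G\subseteq C(X,M)$ and $H\subseteq C(Y,N)$ be interpolating families. If $G$ and $H$ are homeomorphic, then $\dim X=\dim Y$. In particular, $t$-equivalent spaces have the same covering dimension.
\end{thmx}

\begin{thmx}\label{thmB}
Let $X$ and $Y$ be separable metrizable spaces that carry homeomorphic interpolating families. Then $X$ is a countable union of closed subsets, each of them homeomorphic to a closed subset of $Y$.
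\end{thmx}

It follows that the spaces $C_p(2^\omega),C_p([0,1]),C_p([0,1]^2),\dots$ are pairwise non-homeomorphic, and that no two of them even have homeomorphic dense subspaces. Together with Pavlovski\u{\i}'s linear classification \cite{Pavlovskii}, Theorem \ref{thmA} shows that two compact polyhedra of positive dimension are $t$-equivalent if and only if their dimensions agree.

For covering properties an embedding is enough.

\begin{defn}
A space is \emph{Menger} if from every sequence $(\mathcal U_n)$ of open covers one can select finite families $\mathcal V_n\subseteq\mathcal U_n$ such that each point lies in $\bigcup\mathcal V_n$ for some $n$. It is \emph{Hurewicz} if one can arrange that each point lies in $\bigcup\mathcal V_n$ for all but finitely many $n$. It is \emph{Rothberger} if the Menger selection can be made with each $\mathcal V_n$ a singleton.
\end{defn}

Arhangel'ski\u{\i} also asked whether $t$-equivalence preserves the Menger property. Krupski \cite{Krupski} proved this for linear homeomorphisms, after Zdomskyy \cite{Zdomskyy} had done so for the Hurewicz property.

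\begin{thmx}\label{thmC}
Suppose that an interpolating family $G\subseteq C(X,M)$ is homeomorphic to a subspace of $C_p(Y,N)$. Then the following statements hold.
\begin{enumerate}[(i)]
\item $l(X)\leq l(Y)$.
\item If $Y$ is Menger, Hurewicz or Rothberger, then $X$ has the same property.
\end{enumerate}
In particular, $t$-equivalence preserves the Lindel\"of number and these three properties.
\end{thmx}

\begin{rem}
For discrete $X$, part (i) recovers the fact, due to Arhangel'ski\u{\i} and Uspenski\u{\i} \cite{AU}, that $[0,1]^{\omega_1}$ does not embed in $C_p(Y)$ when $Y$ is Lindel\"of. There is no version of Theorem \ref{thmA} for embeddings, since $C_p([0,1])$ embeds in $C_p(2^\omega)$.
\end{rem}

Another question of Arhangel'ski\u{\i} is whether $C_p(X)$ is homeomorphic to its square for every infinite $X$. Compact non-metrizable counterexamples were found by Gul'ko \cite{Gulko90} and Marciszewski \cite{Mar88}. A metrizable non-compact one was found by Krupski and Marciszewski \cite{KM}, who left open the case of metrizable compact spaces. The natural candidate is the \emph{Cook continuum} \cite{Cook}. This is a nondegenerate metrizable continuum $X$ such that every continuous map from a subcontinuum of $X$ into $X$ is either constant or the inclusion. For this space, Pol \cite{Pol} excluded linear homeomorphisms between $C_p(X)$ and its square, and van Mill, Pelant and Pol \cite{vMPP} excluded uniform ones.

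\begin{thmx}\label{thmD}
Let $X$ be the Cook continuum. Then the spaces $C_p(X)^n$, $n\geq1$, are pairwise non-homeomorphic.
\end{thmx}

Let us indicate what is new in the proofs. The method of \cite{Okunev,Cauty,Mar00} attaches to a point $y$ finite subsets of $X$ that control the value $\Phi(g)(y)$ when $g$ is near one fixed function. Such control is a closed condition, but the controlling points need not be unique. We ask instead for a single point $x$ at which a change of $g(x)$ forces a definite change of $\Phi(g)(y)$, and we allow this to happen anywhere in the function space. This condition is still closed, and it determines $x$ uniquely (Lemma \ref{graph}).

The notion of a coordinate on which a function depends essentially is classical for maps on products; for the related factorization theorems see \cite{Arh92}. The reduction to countable families of functions in Section \ref{general} follows the strategy of Gul'ko \cite{Gulko93}. Applications to topological groups are given in Section \ref{groups}.

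\section{Interpolating families on compact spaces}\label{compact}

In this section $M$ and $N$ are compact metric spaces with at least two points. Later we apply the results to $\overline M$ and $\overline N$. The topology of pointwise convergence on a set $Z$ is denoted by $t_p(Z)$.

\begin{defn}
Let $X$ be a set. A \emph{box} in $M^X$ is a product $V=\prod_{x\in X}V_x$ of nonempty open sets, its \emph{sides}, with $V_x=M$ for all but finitely many $x$. Two boxes are \emph{adjacent at $x$} if they have the same side at every point other than $x$.

Let $G$ be dense in $M^X$ and let $u\colon G\to N$ be continuous. For a box $V$ we put $u[V]=u(G\cap V)$, which is a nonempty set. A point $x\in X$ is \emph{essential} for $u$ if there are boxes $V$ and $V'$, adjacent at $x$, such that $\dist(u[V],u[V'])>0$. The set of essential points is denoted by $\supp u$.
\end{defn}

\begin{lem}\label{support}
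Let $G$ be dense in $M^X$. Every continuous map $u\colon G\to N$ is continuous for $t_p(\supp u)$.
\end{lem}

\begin{proof}
We first prove the following claim: if $V$ and $V'$ are boxes with $V_x\cap V'_x\neq\emptyset$ for all $x\in\supp u$, then $\dist(u[V],u[V'])=0$.

Suppose that this distance is $\rho>0$. Shrinking the boxes does not decrease it, so we may assume that $V_x=V'_x$ for all $x\in\supp u$. Let $x_1,\dots,x_k$ be the points where the sides differ. None of them is essential. For $0\leq j\leq k$, let $W^j$ be the box with side $V'_x$ at $x=x_1,\dots,x_j$ and side $V_x$ elsewhere. Then $W^0=V$, $W^k=V'$, and $W^{j-1}$ is adjacent to $W^j$ at $x_j$.

Fix $j$. Since $u$ is continuous at a point of $G\cap W^j$, there is a box $W\subseteq W^j$ with $\diam u[W]<\rho/(k+1)$. Shrink $V$ and $V'$ as follows:
\begin{enumerate}[$\bullet$]
\item at $x=x_1,\dots,x_j$, replace $V'_x$ by $W_x$;
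\item at $x=x_{j+1},\dots,x_k$, replace $V_x$ by $W_x$;
\item at every other $x$, replace both $V_x$ and $V'_x$ by $W_x$.
\end{enumerate}
The new boxes still agree outside $\{x_1,\dots,x_k\}$. The new $W^j$ equals $W$, and each of the other $W^i$ can only become smaller. After doing this for $j=0,\dots,k$ in turn, we have $\diam u[W^j]<\rho/(k+1)$ for all $j$. Since $x_j$ is not essential, $\dist(u[W^{j-1}],u[W^j])=0$ for $1\leq j\leq k$. Hence
\[
\rho\leq\dist(u[W^0],u[W^k])\leq\sum_{j=0}^k\diam u[W^j]<\rho .
\]
This contradiction proves the claim.

Now take $g\in G$ and $\epsilon>0$, and choose a box $V\ni g$ such that $u[V]$ lies within distance $\epsilon$ of $u(g)$. Let $g'\in G$ satisfy $g'(x)\in V_x$ for all $x\in\supp u$. By the claim, $\dist(u[V],u[V'])=0$ for every box $V'\ni g'$. As $u$ is continuous at $g'$, the point $u(g')$ belongs to the closure of $u[V]$. So it is at distance at most $\epsilon$ from $u(g)$.
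\end{proof}

\begin{lem}\label{evaluation}
Let $G$ be dense in $M^X$, let $x\in X$ and let $Z\subseteq X$. If the evaluation $g\mapsto g(x)$ is $t_p(Z)$-continuous on $G$, then $x\in Z$.
\end{lem}

\begin{proof}
If $x\notin Z$, then the evaluation at $x$ maps every nonempty $t_p(Z)$-open subset of $G$ onto a dense subset of $M$. Since $M$ has at least two points, it is not $t_p(Z)$-continuous.
\end{proof}

For the rest of the section we work under the following assumptions.

\begin{enumerate}
\item[$(*)$] $K$ and $L$ are compact spaces with dense subsets $X\subseteq K$ and $Y\subseteq L$. The family $G\subseteq C(K,M)$ is dense in $M^K$. The map $\Phi\colon G\to C(L,N)$ is continuous from $t_p(X)$ to $t_p(Y)$.
\end{enumerate}

Restriction to $X$ identifies $(G,t_p(X))$ with a dense subspace of $M^X$. For $y\in Y$ we have the continuous map
\[
u_y\colon G\to N,\qquad u_y(g)=\Phi(g)(y),
\]
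whose support is a subset of $X$.

\begin{cor}\label{cover}
If $\Phi$ is an embedding of $(G,t_p(X))$ into $(C(L,N),t_p(Y))$, then $X=\bigcup_{y\in Y}\supp u_y$.
\end{cor}

\begin{proof}
Let $Z$ be the union. The maps $u_y$ generate the topology $t_p(X)$, and they are $t_p(Z)$-continuous by Lemma \ref{support}. So every evaluation at a point of $X$ is $t_p(Z)$-continuous, and Lemma \ref{evaluation} applies.
\end{proof}

Next we study how the essential points of $u_y$ move with $y$. Fix a countable base $\mathcal J$ of nonempty open subsets of $M$. Fix also a countable family $\mathcal D$ of closed subsets of $N$ such that any two disjoint closed sets are contained in disjoint members of $\mathcal D$. The finite unions of closures of members of a countable base will do.

\begin{defn}\label{pattern}
A \emph{pattern} $\pi$ on $K$ consists of an integer $k\geq0$, pairwise disjoint closed sets $B_0,\dots,B_k\subseteq K$, open sets $I_0,I_1,J_1,\dots,J_k\in\mathcal J$, and disjoint sets $D_0,D_1\in\mathcal D$. For $g\in G$, let $R(\pi,g)$ be the set of all $(y,x_0,\dots,x_k)\in L\times B_0\times\dots\times B_k$ such that, for $j=0$ and $j=1$,
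\begin{equation}\label{implication}
g(x_0)\in I_j\ \text{ and }\ g(x_i)\in J_i\ \ (1\leq i\leq k)\quad\Longrightarrow\quad\Phi(g)(y)\in D_j .
\end{equation}
We put $R(\pi)=\bigcap_{g\in G}R(\pi,g)$.
\end{defn}

The functions $g$ and $\Phi(g)$ are continuous, the sets $I_j$ and $J_i$ are open, and $D_j$ is closed. So the failure of \eqref{implication} is an open condition. Hence $R(\pi,g)$ and $R(\pi)$ are compact.

\begin{lem}\label{graph}
For every pattern $\pi$, the projection of $R(\pi)$ to the coordinates $(y,x_0)$ is the graph of a continuous map $s_\pi$ from a closed, possibly empty, subset of $L$ into $K$. Moreover, $s_\pi(Y\cap\dom s_\pi)\subseteq X$.
\end{lem}

\begin{proof}
Suppose that $(y,x_0,\dots,x_k)$ and $(y,x'_0,\dots,x'_k)$ belong to $R(\pi)$ and that $x_0\neq x'_0$. The sets $B_i$ are pairwise disjoint, so the conditions
\[
g(x_0)\in I_0,\qquad g(x'_0)\in I_1,\qquad g(x_i),\,g(x'_i)\in J_i\quad(1\leq i\leq k)
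\]
define a box in $M^K$. Take $g\in G$ in this box. The first tuple gives $\Phi(g)(y)\in D_0$ and the second gives $\Phi(g)(y)\in D_1$, which is impossible. So the projection is the graph of a map. This graph is compact, and therefore the domain is closed and the map is continuous.

Now let $(y,x_0,\dots,x_k)\in R(\pi)$ with $y\in Y$, and assume that $x_0\notin X$. Choose $g\in G$ with $g(x_0)\in I_0$ and $g(x_i)\in J_i$ for $1\leq i\leq k$. Then $u_y(g)\in D_0$, so $u_y(g)\notin D_1$. By continuity of $u_y$, there is a finite set $F\subseteq X$ such that $u_y(g')\notin D_1$ whenever $g'\in G$ is close enough to $g$ on $F$. Since $x_0\notin F\cup\{x_1,\dots,x_k\}$ and $G$ is dense in $M^K$, we can find such a $g'$ with $g'(x_i)\in J_i$ for $1\leq i\leq k$ and $g'(x_0)\in I_1$. This contradicts \eqref{implication}.
\end{proof}

We say that a family $\mathcal B$ of closed subsets of $K$ \emph{splits finite sets} if for all distinct $x_0,\dots,x_k\in K$ there are pairwise disjoint $B_0,\dots,B_k\in\mathcal B$ with $x_i\in B_i$. The closures of the members of a base form such a family. A \emph{$\mathcal B$-pattern} is a pattern whose sets $B_i$ belong to $\mathcal B$. There are at most $|\mathcal B|+\omega$ of them.

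\begin{lem}\label{capture}
Suppose that $\mathcal B$ splits finite sets. If $y\in Y$ and $x\in\supp u_y$, then $x=s_\pi(y)$ for some $\mathcal B$-pattern $\pi$.
\end{lem}

\begin{proof}
Let $V^0$ and $V^1$ be boxes in $M^X$, adjacent at $x_0=x$, with $\dist(u_y[V^0],u_y[V^1])>0$. Let $x_1,\dots,x_k$ be the points other than $x_0$ where their common side is not $M$. Choose:
\begin{enumerate}[$\bullet$]
\item pairwise disjoint sets $B_i\in\mathcal B$ with $x_i\in B_i$, for $0\leq i\leq k$;
\item sets $I_j,J_i\in\mathcal J$ with $I_j\subseteq V^j_{x_0}$ and $J_i\subseteq V^0_{x_i}=V^1_{x_i}$;
\item disjoint sets $D_0,D_1\in\mathcal D$ with $u_y[V^j]\subseteq D_j$.
\end{enumerate}
If $g\in G$ satisfies the premise of \eqref{implication}, then $g\in V^j$, and so $\Phi(g)(y)\in D_j$. Thus $(y,x_0,\dots,x_k)\in R(\pi)$ for the resulting pattern $\pi$.
\end{proof}

If $\mathcal S$ is a family of partially defined maps, we write $\mathcal S(y)=\{s(y):s\in\mathcal S,\ y\in\dom s\}$.

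\begin{prop}\label{maps}
Assume $(*)$ and let $K$ be metrizable. Then there is a countable family $\mathcal S$ of continuous maps from closed subsets of $L$ into $K$ such that, for every $y\in Y$,
\[
\supp u_y\subseteq\mathcal S(y)\subseteq X .
\]
In particular, $u_y$ is $t_p(\mathcal S(y))$-continuous.
\end{prop}

\begin{proof}
Take a countable family $\mathcal B$ that splits finite sets, and let $\mathcal S$ consist of the maps $s_\pi$ for all $\mathcal B$-patterns $\pi$. Apply Lemmas \ref{graph}, \ref{capture} and \ref{support}.
\end{proof}

\begin{prop}\label{pieces}
Assume $(*)$ and let $K$ and $L$ be metrizable. Suppose that $H=\Phi(G)$ is dense in $N^L$ and that $\Phi\colon(G,t_p(X))\to(H,t_p(Y))$ is a homeomorphism. Then $X$ is a countable union of relatively closed subsets, each of them homeomorphic to a relatively closed subset of $Y$.
\end{prop}

\begin{proof}
Let $\mathcal S$ and $\mathcal T$ be the families given by Proposition \ref{maps} for $\Phi$ and $\Phi^{-1}$, respectively. For $s\in\mathcal S$ and $t\in\mathcal T$, put
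\[
K_{s,t}=\{x\in\dom t:\ t(x)\in\dom s\ \text{ and }\ s(t(x))=x\}.
\]
This set is compact and $t$ is one-to-one on it, so $t$ embeds it in $L$. Let $x\in K_{s,t}$. If $x\in X$, then $t(x)\in Y$. Conversely, if $t(x)\in Y$, then $x=s(t(x))\in X$. Hence $t$ maps the closed subset $X\cap K_{s,t}$ of $X$ homeomorphically onto the closed subset $Y\cap t(K_{s,t})$ of $Y$.

It remains to check that the sets $K_{s,t}$ cover $X$. Fix $x\in X$ and put $Z=\bigcup_{y\in\mathcal T(x)}\mathcal S(y)$, a subset of $X$. The map $\Phi$ is continuous from $t_p(Z)$ to $t_p(\mathcal T(x))$, and the map $h\mapsto\Phi^{-1}(h)(x)$ is $t_p(\mathcal T(x))$-continuous. Their composition is the evaluation at $x$. By Lemma \ref{evaluation} we have $x\in Z$, that is, $x=s(t(x))$ for some $s$ and $t$.
\end{proof}

\section{Interpolating families on completely regular spaces}\label{general}

Proposition \ref{pieces} already yields Theorems \ref{thmA} and \ref{thmB} for metrizable compact spaces. To treat arbitrary spaces, we pass to small subfamilies defined on quotients of $\beta X$. We shall use the following standard facts (see \cite{Eng89,Eng95}).

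\begin{fact}\label{dimension}
Let $\kappa$ be an infinite cardinal.
\begin{enumerate}[(a)]
\item $\dim\beta X=\dim X$ for every completely regular space $X$.
\item \emph{(Marde\v{s}i\'c \cite{Mardesic})} Every continuous map from a compact space $Z$ into a compact space of weight at most $\kappa$ factors through a continuous map of $Z$ onto a compact space $K$ of weight at most $\kappa$ with $\dim K\leq\dim Z$.
\item The limit of an inverse sequence of compact spaces of dimension at most $n$ has dimension at most $n$.
\item A subspace of a separable metrizable space $Z$ has dimension at most $\dim Z$. If $Z$ is a countable union of closed sets of dimension at most $n$, then $\dim Z\leq n$.
\end{enumerate}
\end{fact}

From now on we identify $g\in C(X,M)$ with $g^\beta$. A \emph{quotient} of $\beta X$ is a continuous map $p$ of $\beta X$ onto a compact space. A map \emph{factors through} $p$ if it is the composition of $p$ with a continuous map.

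\begin{defn}
Let $G\subseteq C(X,M)$ be an interpolating family and let $\kappa$ be an infinite cardinal. A \emph{$\kappa$-stage} is a pair $(p_0,G_0)$ in which $p_0$ is a quotient of $\beta X$ whose range has weight at most $\kappa$, and $G_0$ is a set of at most $\kappa$ members of $G$, all of which factor through $p_0$.

A $\kappa$-stage $(p_1,G_1)$ is a \emph{successor} of $(p_0,G_0)$ if:
\begin{enumerate}[(a)]
\item $p_0$ factors through $p_1$, $G_0\subseteq G_1$, and $\dim p_1(\beta X)\leq\dim X$;
\item whenever $x_1,\dots,x_k\in\beta X$ have distinct images under $p_0$ and $J_1,\dots,J_k\subseteq\overline M$ are nonempty open sets, there is $g\in G_1$ with $g(x_i)\in J_i$ for all $i$.
\end{enumerate}
The \emph{limit} of a sequence $(p_n,G_n)_{n<\omega}$ of successive $\kappa$-stages is the pair $(p,G_\omega)$, where $p$ is the diagonal map $(p_n)_{n<\omega}$, regarded as a map onto its range, and $G_\omega=\bigcup_nG_n$.
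\end{defn}

\begin{lem}\label{stages}
Let $G\subseteq C(X,M)$ be an interpolating family.
\begin{enumerate}[(a)]
\item Every $\kappa$-stage has a successor whose family contains any prescribed set of at most $\kappa$ members of $G$.
\item Let $(p,G_\omega)$ be the limit of a sequence of successive $\kappa$-stages, and put $K=p(\beta X)$. Then $K$ has weight at most $\kappa$ and $\dim K\leq\dim X$. Regarded as a set of continuous functions on $K$, the family $G_\omega$ is dense in $\overline M^{\,K}$. The topology that it inherits from $G$ is $t_p(p(X))$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $(p_0,G_0)$ be given. Choose a family $\mathcal B$ of at most $\kappa$ closed subsets of $p_0(\beta X)$ that splits finite sets. Consider pairwise disjoint $B_1,\dots,B_k\in\mathcal B$ and nonempty members $J_1,\dots,J_k$ of a fixed countable base of $\overline M$. Since $G$ is interpolating, the open sets $\prod_ig^{-1}(J_i)$, $g\in G$, cover the compact set $\prod_ip_0^{-1}(B_i)$. So finitely many functions $g$ suffice to cover it.

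Let $G_1$ consist of these functions, for all choices of the $B_i$ and $J_i$, together with $G_0$ and the prescribed functions. Then $|G_1|\leq\kappa$. We obtain $p_1$ by applying Fact \ref{dimension}(a),(b) to the diagonal of $p_0$ and the members of $G_1$.

(b) The space $K$ is the limit of the inverse sequence $(p_n(\beta X))_{n\geq1}$. This gives the bound on its weight and, by Fact \ref{dimension}(c), the bound on its dimension. Finitely many points with distinct images under $p$ have distinct images under some $p_n$, and then $G_{n+1}$ interpolates approximately at them. The last assertion holds because every member of $G_\omega$ factors through $p$.
\end{proof}

\begin{lem}\label{reduction}
Let $\Phi\colon G\to H$ be a homeomorphism between interpolating families $G\subseteq C(X,M)$ and $H\subseteq C(Y,N)$. Let $p_0$ and $q_0$ be quotients of $\beta X$ and $\beta Y$ with metrizable ranges. Then there are quotients $p$ of $\beta X$ and $q$ of $\beta Y$, with metrizable ranges, such that:
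\begin{enumerate}[(a)]
\item $p_0$ factors through $p$, $q_0$ factors through $q$, and $\dim q(\beta Y)\leq\dim Y$;
\item $p(X)$ is a countable union of closed subsets, each of them homeomorphic to a closed subset of $q(Y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $(p_0,\emptyset)$ and $(q_0,\emptyset)$. By Lemma \ref{stages}(a), we can construct successive $\omega$-stages $(p_n,G_n)$ for $G$ and $(q_n,H_n)$ for $H$ such that
\[
\Phi(G_n)\subseteq H_{n+1}\qquad\text{and}\qquad\Phi^{-1}(H_n)\subseteq G_{n+1}.
\]
Their limits $(p,G_\omega)$ and $(q,H_\omega)$ satisfy $\Phi(G_\omega)=H_\omega$. Lemma \ref{stages}(b) gives (a). It also shows that Proposition \ref{pieces} applies to $\Phi|_{G_\omega}$, the compact spaces $p(\beta X)$ and $q(\beta Y)$, and their dense subsets $p(X)$ and $q(Y)$. This gives (b).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thmA}}]
By symmetry, it is enough to show that $\dim Y\leq n<\infty$ implies $\dim X\leq n$. Take a finite cozero cover of $X$, say by the sets $\{f_i>0\}$, where $f_1,\dots,f_k\colon X\to[0,1]$ are continuous. Apply Lemma \ref{reduction} with $p_0=(f_1^\beta,\dots,f_k^\beta)$ and with $q_0$ constant. By Fact \ref{dimension}(d), we have $\dim q(Y)\leq n$, and then $\dim p(X)\leq n$.

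Each $f_i^\beta$ factors through $p$, so the given cover is the preimage under $p|_X$ of a finite open cover of the metrizable space $p(X)$. The latter has a finite open refinement in which no point belongs to more than $n+1$ sets. Its preimage is a cozero refinement of the given cover with the same property.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thmB}}]
Let $p_0$ and $q_0$ be the extensions to $\beta X$ and $\beta Y$ of the inclusions of $X$ and $Y$ in metrizable compactifications, and apply Lemma \ref{reduction}. Since $p_0|_X$ is an embedding and $p_0$ factors through $p$, the map $p|_X$ is an embedding. The same holds for $q|_Y$. The conclusion is now Lemma \ref{reduction}(b).
\end{proof}

For the Lindel\"of number we use patterns both on $\beta X$ and on a quotient of it.

\begin{proof}[\textbf{Proof of Theorem \ref{thmC}}]
Let $\Phi\colon G\to C_p(Y,N)$ be an embedding. Then $(*)$ holds with $K=\beta X$ and $L=\beta Y$.

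(i) Put $\kappa=l(Y)$, and let $\mathcal U$ be a family of open subsets of $\beta X$ that covers $X$. We must find at most $\kappa$ of its members that cover $X$.

\textit{Step 1.} We claim that for every pattern $\pi$ on $\beta X$ there are sets $T_\pi\subseteq G$ and $\mathcal U_\pi\subseteq\mathcal U$, both of size at most $\kappa$, such that
\begin{equation}\label{smallcover}
y\in Y\ \text{ and }\ (y,x_0,\dots,x_k)\in\bigcap_{g\in T_\pi}R(\pi,g)\quad\Longrightarrow\quad x_0\in\bigcup\mathcal U_\pi .
\end{equation}

Fix $y\in Y$. If $y\in\dom s_\pi$, then $s_\pi(y)\in X$ by Lemma \ref{graph}, and we choose $U_y\in\mathcal U$ containing this point. Otherwise we choose $U_y\in\mathcal U$ arbitrarily. In both cases the compact set
\[
\{y\}\times(B_0\setminus U_y)\times B_1\times\dots\times B_k
\]
is disjoint from $R(\pi)$. Hence it is disjoint from $R_y=\bigcap_{g\in T_y}R(\pi,g)$ for some nonempty finite set $T_y\subseteq G$.

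The tuples in $R_y$ with $x_0\notin U_y$ form a compact set, whose projection to $\beta Y$ omits $y$. Let $O_y$ be the complement of this projection. It is an open neighbourhood of $y$, and every tuple in $R_y$ with first coordinate in $O_y$ has $x_0\in U_y$. Choose $Y'\subseteq Y$ with $|Y'|\leq\kappa$ such that the sets $O_y$, $y\in Y'$, cover $Y$. Then $T_\pi=\bigcup_{y\in Y'}T_y$ and $\mathcal U_\pi=\{U_y:y\in Y'\}$ satisfy \eqref{smallcover}.

\textit{Step 2.} We construct successive $\kappa$-stages $(p_n,G_n)$, starting with $p_0$ constant and $G_0=\emptyset$. Once $(p_n,G_n)$ is defined, choose a family $\mathcal B_n$ of at most $\kappa$ closed subsets of $p_n(\beta X)$ that splits finite sets. Let $\Pi_n$ be the set of patterns on $\beta X$ all of whose sets $B_i$ belong to
\[
\{p_j^{-1}(B):j\leq n,\ B\in\mathcal B_j\}.
\]
We have $|\Pi_n|\leq\kappa$. So, by Lemma \ref{stages}(a), we can choose the next stage with $T_\pi\subseteq G_{n+1}$ for all $\pi\in\Pi_n$.

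Let $(p,G_\omega)$ be the limit, and put
\[
\Pi=\bigcup_{n<\omega}\Pi_n,\qquad\mathcal U'=\bigcup_{\pi\in\Pi}\mathcal U_\pi .
\]
Then $|\mathcal U'|\leq\kappa$, and $T_\pi\subseteq G_\omega$ for all $\pi\in\Pi$.

\textit{Step 3.} We show that $\mathcal U'$ covers $X$. By Lemma \ref{stages}(b), assumption $(*)$ also holds for the embedding $\Phi|_{G_\omega}$, the compact space $p(\beta X)$ and its dense subset $p(X)$. Let $\mathcal B$ be the family of preimages of the members of the $\mathcal B_n$ under the projections $p(\beta X)\to p_n(\beta X)$. This family splits finite sets.

Take $x\in X$. Apply Corollary \ref{cover} and Lemma \ref{capture} to $\Phi|_{G_\omega}$. We obtain $y\in Y$, a $\mathcal B$-pattern $\pi'$ on $p(\beta X)$, and points $z_0=p(x),z_1,\dots,z_k$ such that
\[
(y,z_0,\dots,z_k)\in R(\pi',g)\qquad\text{for all }g\in G_\omega .
\]
Replacing the closed sets $B_i$ of $\pi'$ by their preimages under $p$ gives a pattern $\pi\in\Pi$. Put $x_0=x$ and choose $x_i\in p^{-1}(z_i)$ for $1\leq i\leq k$. Every $g\in G_\omega$ factors through $p$, so $(y,x_0,\dots,x_k)\in R(\pi,g)$ for all $g\in G_\omega$, and in particular for all $g\in T_\pi$. By \eqref{smallcover}, $x\in\bigcup\mathcal U_\pi\subseteq\bigcup\mathcal U'$.

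\smallskip
(ii) Each of the three properties implies the Lindel\"of property. Each is also preserved by closed subspaces, continuous images and countable unions. Assume that $Y$ has one of them. By (i), the space $X$ is Lindel\"of. As in \cite{Kocinac}, we reduce the problem to a metrizable image of $X$.

Given a sequence of open covers of $X$, refine each of them by a countable cozero cover. Let $p_0$ be the diagonal of the extensions to $\beta X$ of countably many $[0,1]$-valued functions that define all these cozero sets. Let $(p,G_\omega)$ be the limit of a sequence of successive $\omega$-stages that starts with $(p_0,\emptyset)$. Corollary \ref{cover} and Proposition \ref{maps}, applied to $\Phi|_{G_\omega}$, give a countable family $\mathcal S$ of continuous maps with closed domains in $\beta Y$ such that
\[
p(X)=\bigcup_{s\in\mathcal S}s(Y\cap\dom s).
\]
Therefore $p(X)$ has the property in question. Our cozero covers are preimages of open covers of $p(X)$. So the required selection can be made in $p(X)$ and pulled back to $X$.
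\end{proof}

\section{Interpolating families in topological groups}\label{groups}

The problem of telling precompact groups apart by their topology alone was raised by van Douwen for the Bohr topology (see \cite{Dikranjan}). Theorem \ref{thmA} provides an invariant for the precompact topologies defined by independent sets of characters.

Let $A$ be a discrete abelian group with compact dual $\widehat A$. We call $X\subseteq\widehat A$ \emph{independent} if it is linearly independent over $\mathbb Z$. If $X$ separates the points of $A$, then $t_p(X)$ is a Hausdorff precompact group topology on $A$.

\begin{cor}\label{independent}
Let $A$ and $B$ be abelian groups, and let $X\subseteq\widehat A$ and $Y\subseteq\widehat B$ be compact independent sets that separate points. If $(A,t_p(X))$ and $(B,t_p(Y))$ are homeomorphic, then $\dim X=\dim Y$.
\end{cor}

\begin{proof}
Evaluation identifies $(A,t_p(X))$ with a subgroup of $C_p(X,\T)$. A nontrivial character of $\T^X$ that vanished on this subgroup would be a nontrivial integer relation among the members of $X$. So $A$ is dense in $\T^X$, that is, $A$ is an interpolating family. The same is true of $B$, and Theorem \ref{thmA} applies.
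\end{proof}

Every metrizable compact space $X$ occurs in this way for a countable group $A$: take a countable uniformly dense subgroup of $C(X,\T)$. Although such an $A$ is a zero-dimensional space, its topological type determines $\dim X$.

The second application concerns the spaces $CHom(\,\cdot\,,\U(n))$ of continuous homomorphisms into the unitary group of degree $n$, which are studied in \cite{FHT}. Let $F(X)$ be the free (Markov) topological group on $X$.

\begin{cor}
If $CHom(F(X),\U(n))$ and $CHom(F(Y),\U(m))$ are homeomorphic in their pointwise topologies, then $\dim X=\dim Y$ and $l(X)=l(Y)$.
\end{cor}

\begin{proof}
Restriction to $X$ is a continuous bijection of $CHom(F(X),\U(n))$ onto $C_p(X,\U(n))$. Its inverse is continuous, because the value of a homomorphism at a word depends continuously on its values at the letters. Since $\U(n)$ is path-connected, the result follows from Remark \ref{examples} and Theorems \ref{thmA} and \ref{thmC}.
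\end{proof}

\section{Function spaces on the Cook continuum}

In this section $X$ is the Cook continuum. We shall use the standard fact that every nonempty open subset of a nondegenerate continuum contains a nondegenerate subcontinuum.

\begin{lem}\label{point}
Let $\mathcal S$ be a countable family of continuous maps from closed subsets of $X$ into $X$, and assume that $\mathcal S$ is closed under composition. Then there are $a\in X$ and $Z\subseteq X\setminus\{a\}$ such that $\mathcal S(a)\subseteq Z\cup\{a\}$ and $\mathcal S(z)\subseteq Z$ for all $z\in Z$.
\end{lem}

\begin{proof}
Call $x\in X$ \emph{bad} for a pair $(s,s')\in\mathcal S\times\mathcal S$ if $x\in\dom(s'\circ s)$, $s(x)\neq x$ and $s'(s(x))=x$. We claim that every nondegenerate continuum $Q\subseteq X$ contains a nondegenerate subcontinuum with no bad points for $(s,s')$.

If $Q$ is not contained in the closed set $\dom(s'\circ s)$, take a nondegenerate subcontinuum of $Q$ that misses this set. Otherwise $s|_Q$ is either the inclusion or a constant map with some value $c$. In the first case $Q$ itself will do. In the second case take a nondegenerate subcontinuum of $Q\setminus\{s'(c)\}$.

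Treating the countably many pairs in turn, we obtain a decreasing sequence of continua. A point $a$ in their intersection is bad for no pair. Put $Z=\mathcal S(a)\setminus\{a\}$. If $z=s(a)\in Z$ and $z\in\dom s'$, then $s'(z)\in\mathcal S(a)$ because $\mathcal S$ is closed under composition. Also $s'(z)\neq a$, because $a$ is not bad. Thus $s'(z)\in Z$.
\end{proof}

The lemma isolates a single coordinate $a$. To finish, we compare the two function spaces by deleting a neighbourhood of zero in that coordinate. This last step is in the spirit of \cite{Mar88,KM}.

\begin{proof}[\textbf{Proof of Theorem \ref{thmD}}]
We identify $C_p(X)^n$ with $C_p(X,\R^n)$. Suppose that $m\neq n$ and that
\[
\Phi\colon C_p(X,\R^m)\to C_p(X,\R^n)
\]
is a homeomorphism. After a translation we may assume that $\Phi(0)=0$.

Apply Proposition \ref{maps} to $\Phi$ and to $\Phi^{-1}$, with $K=L=Y=X$. Let $\mathcal S$ be the countable family of all finite compositions of the resulting maps. Their domains are closed. For every $x\in X$, both $g\mapsto\Phi(g)(x)$ and $h\mapsto\Phi^{-1}(h)(x)$ are $t_p(\mathcal S(x))$-continuous. Take $a$ and $Z$ as in Lemma \ref{point}. Then $\Phi$ is a homeomorphism when both spaces carry $t_p(Z)$, and also when both carry $t_p(Z\cup\{a\})$.

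By continuity at $0$ for the second of these topologies, there are $\epsilon>0$ and $t_p(Z)$-neighbourhoods of zero $V_1\subseteq C(X,\R^n)$ and $U_1\subseteq C(X,\R^m)$ such that
\begin{align}
h\in V_1,\ |h(a)|\leq\epsilon&\quad\Longrightarrow\quad|\Phi^{-1}(h)(a)|<1,\label{first}\\
g\in U_1,\ g(a)=0&\quad\Longrightarrow\quad|\Phi(g)(a)|\leq\epsilon.\label{second}
\end{align}
Here $V_1$ and $\epsilon$ are chosen first, and then $U_1$. Since $\Phi$ is a homeomorphism for $t_p(Z)$, there are a finite set $F\subseteq Z$ and $\delta>0$ such that
\[
V=\{h\in C(X,\R^n):|h(z)|<\delta\text{ for all }z\in F\}\subseteq V_1\cap\Phi(U_1).
\]
For the same reason, there is a finite set $F'\subseteq Z$ such that $\Phi(g)\in V$ whenever $g$ vanishes on $F'$. As $a\notin Z$, we can choose $\varphi\in C(X,\R)$ with $\varphi(a)=1$ that vanishes on $F\cup F'$.

Consider the subspace $P=\{h\in V:|h(a)|>\epsilon\}$ of $C_p(X,\R^n)$. The map $h\mapsto(h(a),\,h-\varphi\,h(a))$ is a homeomorphism of $P$ onto
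\[
\{w\in\R^n:|w|>\epsilon\}\times\{h\in V:h(a)=0\}.
\]
The second factor is nonempty and convex. So $P$ is homotopy equivalent to the sphere $S^{n-1}$.

Let $v\in S^{m-1}$. The function $\varphi v$ vanishes on $F'$, so $\Phi(\varphi v)\in V$. Since $|\varphi(a)v|=1$, it follows from \eqref{first} that $\Phi(\varphi v)\in P$. On the other hand, if $h\in P$, then $\Phi^{-1}(h)\in U_1$, and \eqref{second} gives $\Phi^{-1}(h)(a)\neq0$. We have therefore defined continuous maps
\[
S^{m-1}\longrightarrow P\longrightarrow\R^m\setminus\{0\},\qquad v\mapsto\Phi(\varphi v),\quad h\mapsto\Phi^{-1}(h)(a),
\]
whose composition is the inclusion. This inclusion induces a nonzero map on reduced singular homology in degree $m-1$. But the reduced homology of $P$ vanishes in that degree, because $m\neq n$. This contradiction proves the theorem.
\end{proof}

\end{document}
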